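# Moments of the critical stochastic heat flow on shrinking balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the average density of the critical two-dimensional stochastic heat flow on a ball of radius $\varepsilon$. Our main result is that its moment of any complex order $z$ equals $(\Psi(z)+o(1))(\log 1/\varepsilon)^{z(z-1)/2}$, where $\Psi$ is entire and positive on the real axis. This proves, in a sharper form, a conjecture of Liu and Zygouras on fractional moments, and answers their question on integer moments. It also gives exact asymptotics for both tails. The proof rests on heat kernel and Hölder estimates for the planar $N$-body problem, which we obtain by the weighted-measure method that Degeratu and Mazzeo used on quasi-asymptotically conical spaces.

## 1. Introduction

Let $\xi$ be a space-time white noise on $\mathbb R\times\mathbb R^2$, and let $\xi_\delta$ be its mollification in space at scale $\delta$. Consider the Itô equation

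$$\partial_t u=\tfrac12\Delta u+\sqrt\beta\,u\,\xi_\delta,\qquad \beta=\frac{2\pi}{\log(1/\delta)}+\frac{\varrho}{\log^2(1/\delta)},\tag{1.1}$$

where $\varrho\in\mathbb R$ is fixed and $\Delta=\sum\partial_i^2$. As $\delta\to0$, its fundamental solution converges in law to a random measure $\mathscr Z_{s,t}(dx,dy)$, the critical stochastic heat flow. This flow was constructed from directed polymers by Caravenna, Sun and Zygouras [CSZ23], and from (1.1) by Tsai [Ts], whose normalization we follow. Its integer moments against fixed test functions are given by the semigroup of a planar Bose gas with point interactions [BC, CSZ19, GQT].

We are concerned with small scales. Fix $T>0$ and a bounded, compactly supported probability density $\varphi$, such as the uniform density on the unit disc. Put $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$ and

$$\mathscr Z_T(dx)=\mathscr Z_{0,T}(dx,\mathbb R^2),\qquad Z_\varepsilon=\int\varphi_\varepsilon\,d\mathscr Z_T .$$

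Then $\mathbb EZ_\varepsilon=1$. The existing results about $Z_\varepsilon$ have several levels of precision. The coarsest is that $\mathscr Z_T$ is singular, so that $Z_\varepsilon\to0$ in probability [CSZ25]. Gu and Tsai [GT] proved a central limit theorem for $\log Z_\varepsilon$. For integers $z\ge2$, Liu and Zygouras [LZ] proved that

$$c\,(\log\tfrac1\varepsilon)^{z(z-1)/2}\le\mathbb EZ_\varepsilon^z\le(\log\tfrac1\varepsilon)^{z(z-1)/2+o(1)}.\tag{1.2}$$

They asked whether the $o(1)$ can be removed. They also conjectured that the same exponent holds for $z\in[0,1]$, which is the range relevant to the multifractal structure of $\mathscr Z_T$. Both matters are settled by our main

**Theorem 1.3.** *The variable $Z_\varepsilon$ is almost surely positive and has finite moments of every real order. There is an entire function $\Psi$, positive on $\mathbb R$ and independent of $\varphi$, such that as $\varepsilon\to0$,*

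$$\mathbb EZ_\varepsilon^z=(\log\tfrac1\varepsilon)^{z(z-1)/2}\Big(\Psi(z)+O\big((\log\tfrac1\varepsilon)^{-1/3}\big)\Big).\tag{1.4}$$

*If $u_\delta$ is the solution of (1.1) with initial value $1$, then as $\delta\to0$,*

$$\mathbb E\,u_\delta(T,0)^z=(\log\tfrac1\delta)^{z(z-1)/2}\big(\Psi(z)+o(1)\big).\tag{1.5}$$

*Both statements hold uniformly for $z$ in compact subsets of $\mathbb C$.*

The proof is completed in §6. In the language of [FMN], the theorem says that $\log Z_\varepsilon$ converges in the mod-Gaussian sense on the whole plane.

The method comes from the work of Degeratu and Mazzeo [DM]. They study Schrödinger operators on spaces with many nested strata at infinity. They conjugate the operator by a product $h$ of weight functions attached to the strata, and verify volume doubling and the Poincaré inequality for the measure $h^2\,dV$. The theory of Grigor'yan and Saloff-Coste then gives sharp heat kernel bounds, with no need for a parametrix near the strata.

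Here the strata are the collision planes $\{x_i=x_j\}$ in $\mathbb R^{2N}$, and $h$ is a product of logarithms. One difference is that the potential left after conjugation has no sign, so the domination argument of [DM] does not apply. This potential is a sum of three-body terms, and we show that it is small in the Kato sense. The result is a two-sided heat kernel bound, uniform in $\delta$ (Theorem 3.6).

Since $N$-body estimates see only integer moments, it may not be clear how they can determine the others. The link is the Harnack inequality, which comes with doubling and the Poincaré inequality. It forces four-body solutions that are odd under an exchange of two particles to vanish at a power rate on the collision plane. It follows that the flow forgets the shape of its initial datum very quickly (Proposition 4.7). Thus $Z_\varepsilon$ is, to high accuracy, a product of factors close to $1$, each of which depends only on its neighbours. We expand this product in §5.

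In §7 we derive consequences and compare our results and methods with earlier work. We do not find a formula for $\Psi$, and we do not track our constants as $|z|\to\infty$.

## 2. Collision geometry

This section introduces the $N$-body operator and its weight functions. Throughout, $\delta$ is small. We write $f_1\preceq f_2$ if $f_1\le Cf_2$, and $f_1\asymp f_2$ if the reverse inequality also holds. Constants may depend on $\varrho$, $T$, $N$, the mollifier, and any exponents or parameters declared fixed. **They never depend on $\delta$.** The centred Gaussian density with covariance $tI$, in any dimension, is denoted $g_t$.

### 2.1 The $N$-body operator

Let $\eta\in C_c^\infty(\mathbb R^2)$ be a radial probability density supported in $\{|x|\le\frac12\}$. Put $\eta_\delta=\delta^{-2}\eta(\cdot/\delta)$, $\xi_\delta=\eta_\delta*\xi$ and $V=\beta\,\eta_\delta*\eta_\delta$. The fundamental solution of (1.1) is given by the Feynman–Kac formula

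$$\int\mathcal Z_{s,t}(x,y)f(y)\,dy=E_{s,x}\Big[e^{\sqrt\beta\int_s^t\xi_\delta(r,B_r)\,dr-\frac12V(0)(t-s)}f(B_t)\Big],\tag{2.1}$$

where $B$ is a planar Brownian motion. The kernel $\mathcal Z_{s,t}$ depends only on the noise in $[s,t]$, satisfies the Chapman–Kolmogorov equation, and has mean $g_{t-s}(x-y)$. Writing $x_{ij}=x_i-x_j$, we have

$$\mathbb E\prod_{i=1}^N\mathcal Z_{s,t}(x_i,y_i)=P_{t-s}(x,y),\qquad P_t=e^{tH},\qquad H=\tfrac12\Delta+\sum_{i<j}V(x_{ij}).\tag{2.2}$$

We use one fact about the limit [Ts]. The measures $\mathcal Z_{0,T}(x,y)\,dx\,dy$ converge in law, in the vague topology, to $\mathscr Z_{0,T}$, which has the same mean. Since the mean does not depend on $\delta$, approximation in $L^1$ shows that $\iint\varphi_\varepsilon(x)\mathcal Z_{0,T}(x,y)\,dx\,dy$ converges in law to $Z_\varepsilon$.

### 2.2 A motivating example: two particles

Set $\lambda(r)=1+\log_+(1/r)$. We often use that $r\lambda(r)$ is increasing, that $\lambda(r^2)\asymp\lambda(r)$, and that

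$$0\le\lambda(r)-\lambda(r')\le\log(r'/r)\qquad(r\le r').\tag{2.3}$$

When $N=2$, the operator $H$ acts on functions of $x_{12}$ as $\Delta+V$. The critical choice of $\beta$ gives this operator a logarithmic zero mode on a disc of fixed size.

**Lemma 2.4.** *There are a constant $r_0>0$ and a smooth radial function $w\ge1$ on $\mathbb R^2$ such that*

$$w=\lambda(|x|+\delta)+O(1),\qquad|\nabla w|\preceq(|x|+\delta)^{-1},\qquad\Delta w+Vw=O(1).$$

*Moreover $\Delta w+Vw=0$ for $|x|\le r_0$, and $w=1$ for $|x|\ge1$.*

*Proof.* Let $f$ be the radial solution of $\Delta f+\beta(\eta*\eta)f=0$ with $f(0)=1$. On the unit disc, $f=1+O(\beta)$ and $\nabla f=O(\beta)$. Outside it, $f=f(1)-\gamma\log|x|$, where

$$\gamma=\frac\beta{2\pi}\int(\eta*\eta)f=\frac{\beta}{2\pi}(1+O(\beta)).$$

Hence $\gamma^{-1}$ and $\gamma^{-1}f(1)$ both equal $\log(1/\delta)+O(1)$.

The function $w_0=\gamma^{-1}f(\cdot/\delta)$ solves $\Delta w_0+Vw_0=0$. For $|x|\le\delta$ it equals $\log(1/\delta)+O(1)$ and has gradient $O(1/\delta)$. For $|x|\ge\delta$ it equals $\log(a/|x|)$, with $\log a=O(1)$. Choose $r_0<\frac12$, independent of $\delta$, so that $a\ge2er_0$. Set $w=\chi w_0+1-\chi$, where $\chi$ is a radial cutoff equal to $1$ for $|x|\le r_0$ and to $0$ for $|x|\ge2r_0$. ∎

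### 2.3 Weight functions

For $x\in\mathbb R^{2N}$ and $r>0$, define

$$h(x)=\prod_{i<j}w(x_{ij}),\qquad h_r(x)=\prod_{i<j}\lambda(|x_{ij}|+\delta+r),\qquad\Omega_r(x)=\prod_{i<j}\omega_r(x_{ij}),\tag{2.5}$$

where $\omega_r(y)=1+\log(1+r/|y|)/\lambda(r)$ for $y\in\mathbb R^2$. The function $h_r$ is the typical size of $h$ on a ball of radius $r$, and $\Omega_r$ controls the deviation from it.

**Lemma 2.6.**

(a) *$h_r(y)\le h_r(x)\big(1+\log(1+2|x-y|/r)\big)^{N(N-1)/2}$.*

(b) *For $y\in\mathbb R^2$, $\lambda(|y|+\delta)\le2\omega_r(y)\lambda(|y|+\delta+r)$. Hence $h_r\preceq h\preceq h_r\Omega_r$.*

(c) *If a random vector $X\in\mathbb R^2$ has density $\preceq\rho^{-2}$, then for each $q<\infty$,*

$$\|\omega_r(X)\|_q\preceq1+\log(1+r/\rho)/\lambda(r).$$

*Proof.* Part (a) follows from (2.3) and $\lambda\ge1$. So does (b) when $|y|+\delta\ge r$. When $|y|+\delta<r$, use (2.3) together with $\lambda(|y|+\delta+r)\ge\lambda(2r)\ge\lambda(r)/2$. For (c), note that $\log(1+r/|X|)\le\log(1+r/\rho)+\log(1+\rho/|X|)$, and that the last term has bounded moments. ∎

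By (c) and Hölder's inequality, $\Omega_r$ has bounded moments under any law for which each difference $x_{ij}$ has density $\preceq r^{-2}$.

### 2.4 Action on the weight functions

Let $d\mu=h^2dx$, and let $\mathcal L=\frac12h^{-2}\operatorname{div}(h^2\nabla\,\cdot\,)$ be the associated weighted Laplacian.

**Proposition 2.7.** *The Doob transform of $H$ is $h^{-1}\circ H\circ h=\mathcal L+W$, where $W=Hh/h$ satisfies*

$$|W|\preceq1+\sum_{i,j,k\ \mathrm{distinct}}b(x_{ij})\,b(x_{ik}),\qquad b(y)=\frac1{|y|\lambda(|y|)}.$$

*If $N=2$, then $W=0$ for $|x_{12}|\le r_0$.*

*Proof.* The first identity is the product rule. Expanding $\Delta h/h=\Delta\log h+|\nabla\log h|^2$ gives

$$W=\sum_{i<j}\frac{\Delta w+Vw}{w}(x_{ij})+\sum_i\ \sum_{j<k;\ j,k\ne i}\nabla\log w(x_{ij})\cdot\nabla\log w(x_{ik}).$$

Now use Lemma 2.4. It gives $|\nabla\log w|\preceq b$, because $r\lambda(r)$ is increasing. ∎

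A single term $b(x_{ij})^2$ would be too singular for what follows. All such terms have cancelled against $V$.

## 3. The heat kernel

We first estimate the heat kernel of $\mathcal L$, and then restore $W$. For each fixed $\delta$, all coefficients are smooth and bounded.

### 3.1 The Grigor'yan and Saloff-Coste bounds

**Proposition 3.1.** *We have $\mu(B(x,r))\asymp r^{2N}h_r(x)^2$. The space $(\mathbb R^{2N},\mu)$ satisfies volume doubling and the scale-invariant Poincaré inequality*

$$\int_{B(x,r)}|f-\bar f|^2d\mu\preceq r^2\int_{B(x,r)}|\nabla f|^2d\mu ,$$

*where $\bar f$ is the $\mu$-average of $f$ over the ball.*

*Proof.* By Lemma 2.6, the Lebesgue average of $h^2$ over $B(x,r)$ is $\asymp h_r(x)^2$, and that of $h^{-2}$ is $\preceq h_r(x)^{-2}$. Thus $h^2$ is a Muckenhoupt $A_2$ weight, with a constant independent of $\delta$. Such weights are doubling and satisfy the Poincaré inequality, with constants depending only on the dimension and the $A_2$ constant [FKS]. ∎

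By the theorem of Grigor'yan and Saloff-Coste [Gr, SC], these two properties imply two-sided Gaussian bounds and the parabolic Harnack inequality. The constants depend only on those in Proposition 3.1. Hence the heat kernel $p_t$ of $\mathcal L$ with respect to $\mu$ satisfies

$$g_{t/C}(x-y)\preceq h_{\sqrt t}(x)\,h_{\sqrt t}(y)\,p_t(x,y)\preceq g_{Ct}(x-y).\tag{3.2}$$

Moreover, there is $\alpha_0>0$ such that every bounded solution of $\partial_tv=\mathcal Lv$ on a cylinder $\mathcal C_r=(t-r^2,t]\times B(x,r)$ satisfies

$$\operatorname{osc}_{\mathcal C_\rho}v\preceq(\rho/r)^{\alpha_0}\sup_{\mathcal C_r}|v|\qquad(\rho\le r).\tag{3.3}$$

By Lemma 2.6(a), we may replace $h_{\sqrt t}(x)$ by $h_{\sqrt t}(y)$ in (3.2), or conversely, at the cost of changing $C$.

### 3.2 The three-body term

Let $X_t$ be the diffusion generated by $\mathcal L$, and let $\mathbf E_x$ denote its expectation.

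**Lemma 3.4.** *For $t\le T$,*

$$\kappa(t):=\sup_x\mathbf E_x\int_0^t|W(X_s)|\,ds\preceq1/\lambda(t).$$

*Proof.* Put $r=\sqrt s$. By (3.2) and Lemma 2.6(b), the Lebesgue density of $X_s$ is $\preceq\Omega_r(y)^2g_{Cs}(x-y)$. By (2.3),

$$b(y)\le\frac{1+\log_+(|y|/r)}{|y|\lambda(r)}\le\frac{|y|^{-1}+r^{-1}}{\lambda(r)} .$$

So the $L^{3/2}$ norm of $b$ under any planar Gaussian of variance $Cs$ is $\preceq(r\lambda(r))^{-1}$.

Apply Hölder's inequality with exponent $3$ on $\Omega_r^2$ and exponent $\frac32$ on $b(y_{ij})b(y_{ik})$. In the second factor, integrate first in $y_j$ and $y_k$. This gives

$$\mathbf E_x|W(X_s)|\preceq1+\frac1{s\lambda(s)^2}.$$

Integration in $s$ finishes the proof. ∎

Khasminskii's lemma [AS] states that if $U\ge0$ and $\sup_x\mathbf E_x\int_0^tU(X_s)\,ds\le\frac12$, then $\sup_x\mathbf E_x\exp\int_0^tU(X_s)\,ds\le2$. Together with the Markov property, it gives for each fixed $q>0$

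$$\sup_x\mathbf E_x\exp\Big(q\int_0^T|W(X_s)|\,ds\Big)\preceq1.\tag{3.5}$$

**Theorem 3.6.** *For $0<t\le T$ and all $x,y\in\mathbb R^{2N}$,*

$$g_{t/C}(x-y)\preceq\frac{h_{\sqrt t}(x)\,h_{\sqrt t}(y)}{h(x)\,h(y)}\,P_t(x,y)\preceq g_{Ct}(x-y).$$

*Proof.* Let $k_t^{q}$ be the kernel of $e^{t(\mathcal L+qW)}$ with respect to $\mu$. Then $k^0_t=p_t$ and $P_t(x,y)=h(x)h(y)k^1_t(x,y)$. The Feynman–Kac formula, the Cauchy–Schwarz inequality and (3.5) give

$$|e^{t(\mathcal L+qW)}F(x)|^2\preceq\int p_t(x,y)F(y)^2d\mu(y)\preceq t^{-N}h_{\sqrt t}(x)^{-2}\|F\|_{L^2(\mu)}^2 .$$

This bounds the $L^2(\mu)$ norm of $k^q_t(x,\cdot)$. By symmetry and the semigroup property,

$$k_t^q(x,y)\preceq t^{-N}h_{\sqrt t}(x)^{-1}h_{\sqrt t}(y)^{-1}.$$

The Cauchy–Schwarz inequality on the bridge of $X$ gives $(k_t^1)^2\le k_t^2\,p_t$ and $p_t^2\le k_t^1\,k_t^{-1}$, where $2$ and $-1$ are values of $q$. The first inequality and (3.2) give the upper bound. The second gives the lower bound. ∎

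From this theorem, Lemma 2.6 and (3.5), we obtain for $t\le T$

$$P_t1\preceq\Omega_{\sqrt t},\qquad P_t1\le P_th\preceq h,\qquad P_T1\asymp h.\tag{3.7}$$

### 3.3 Odd solutions

**Proposition 3.8.** *There is $\alpha>0$ with the following property. Let $F$ be continuous, with $|F|\le h$, and odd under the exchange of $x_1$ and $x_2$. Then for $0<t\le T$,*

$$|P_tF(x)|\preceq h(x)\big(|x_{12}|/\sqrt t\big)^\alpha.$$

*Proof.* The function $v=h^{-1}P_tF$ is odd, is bounded by (3.7), and solves $\partial_tv=\mathcal Lv+Wv$. Fix $\bar x$ with $\bar x_1=\bar x_2$. For $r<\sqrt t$, put $\mathcal C_r=(t-r^2,t]\times B(\bar x,r)$ and $S(r)=\sup_{\mathcal C_r}|v|$.

Let $v'$ solve $\partial_tv'=\mathcal Lv'$ on $\mathcal C_r$, with $v'=v$ on the parabolic boundary. Then $|v'|\le S(r)$, and $|v-v'|\le\kappa(r^2)S(r)$ by Duhamel's formula. Both $\mathcal L$ and $\mathcal C_r$ are invariant under the exchange. So $v'$ is odd and vanishes at $(t,\bar x)$.

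By (3.3), there is a fixed $\theta\in(0,1)$ such that $|v'|\le\frac14S(r)$ on $\mathcal C_{\theta r}$. By Lemma 3.4, $\kappa(r^2)\le\frac14$ whenever $r\le c\sqrt t$, for a small fixed $c$. For such $r$ we get $S(\theta r)\le\frac12S(r)$. Iteration gives $S(r)\preceq(r/\sqrt t)^\alpha$. Finally, take $\bar x$ to be the projection of $x$ onto the collision plane. ∎

## 4. Estimates on the mass

We now translate these estimates into statements about (1.1).

**Definition 4.1.** Fix $A\ge1$. A *datum of scale* $s\in(0,T/2]$ consists of a time $\sigma\in[0,s]$ and a probability density $\phi\le Ag_{As}$ on $\mathbb R^2$. Its *solution* and *mass* are

$$u(t,y)=\int\phi(x)\mathcal Z_{\sigma,t}(x,y)\,dx,\qquad M_t=\int u(t,y)\,dy.$$

A time $t\in[\sigma,T]$ is *short* if $t\le s\exp(2\log^2\lambda(s))$.

The two examples we need are $(s,g_s)$, of scale $s$, and $(0,\varphi_\varepsilon)$, of scale $\varepsilon^2$. The mass is a positive continuous martingale with mean $1$, and

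$$d\langle M\rangle_t=\iint V(y_{12})\,u(t,y_1)u(t,y_2)\,dy\,dt.$$

### 4.1 Moments of real order

**Lemma 4.2.** *Put $\tau=t-\sigma$ and $\Lambda=1+\log(1+\tau/s)/\lambda(\tau)$. Then*

$$\mathbb E\prod_{i=1}^Nu(t,y_i)\preceq\Lambda^{N(N-1)/2}\,\frac{h(y)}{h_{\sqrt\tau}(y)}\,g_{C(s+\tau)}(y),\qquad\mathbb EM_t^N\preceq\Lambda^{N(N-1)/2}.$$

*Here $\Lambda\preceq\lambda(s)$ always, and $\Lambda\preceq1$ if $t$ is short.*

*Proof.* By (2.2), Theorem 3.6 and Lemma 2.6(b), the first expectation is

$$\preceq\frac{h(y)}{h_{\sqrt\tau}(y)}\int\Omega_{\sqrt\tau}(x)\,g_{As}(x)\,g_{C\tau}(x-y)\,dx.$$

The product of the two Gaussians is $g_{As+C\tau}(y)$ times a Gaussian density in $x$ with variance $\asymp\min(s,\tau)$. Lemma 2.6(c) gives the first bound. Integrating it in $y$, with $h/h_{\sqrt\tau}\preceq\Omega_{\sqrt\tau}$, gives the second. The bounds on $\Lambda$ follow from (2.3). ∎

Negative moments come from Gaussian convexity, by the argument of Paouris and Valettas [PV].

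**Lemma 4.3.** *If $\mathbb EM_t^2\le e^{S^2}$ with $S\ge1$, then $\mathbb EM_t^{-a}\le e^{C_aS^2}$ for every $a>0$.*

*Proof.* Expand the noise in an orthonormal basis, and let $M$ be the conditional expectation of $M_t$ given the first $n$ coordinates. By martingale convergence and Fatou's lemma, it suffices to treat $M$. We have $\mathbb EM=1$ and $\mathbb EM^2\le e^{S^2}$. By (2.1), $M$ is a mixture of exponentials of affine functions, so $\log M$ is a convex function on $\mathbb R^n$.

Let $\Phi$ be the normal distribution function. Ehrhard's inequality [Eh] states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Hence $G(x)=\Phi^{-1}(\mathbb P(\log M\le x))$ is concave.

The Paley–Zygmund inequality gives $\mathbb P(\log M>-1)\ge e^{-2S^2}$, so $G(-1)\le2S$. Markov's inequality gives $\mathbb P(\log M>x)\le e^{-x}$, so $G(CS^2)\ge3S$ for a universal $C$. By concavity,

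$$\mathbb P(\log M\le-1-y)\le\Phi(2S-cy/S)\qquad(y\ge0).$$

Integrating this bound proves the lemma. ∎

**Corollary 4.4.** *For each real $a$ we have $\mathbb EM_t^a\preceq\lambda(s)^C$. If $t$ is short, then $\mathbb EM_t^a\preceq1$.*

The second moment can be found more precisely.

**Lemma 4.5.** *There is $c_\delta\asymp1$, independent of the datum, such that*

$$\mathbb EM_T^2=c_\delta\,\lambda(\sqrt s+\delta)+O(1).$$

*Proof.* Take $N=2$, and put $v=P_t1/h$ and $c_\delta=v(T,0)$. By (3.7), $v$ is bounded and $c_\delta\asymp1$. Since $W=0$ near the collision plane, (3.3) gives $|v(T-\sigma,x)-c_\delta|\preceq(\sqrt s+|x|)^{\alpha_0}$. Now

$$\mathbb EM_T^2=\iint\phi(x_1)\phi(x_2)\,w(x_{12})\,v(T-\sigma,x)\,dx .$$

Replacing $v$ by $c_\delta$ costs $O(\lambda(s)s^{\alpha_0/2})=O(1)$. Finally, $|w(x_{12})-\lambda(\sqrt s+\delta)|\le C+\big|\log(|x_{12}|/\sqrt s)\big|$, and the right side has bounded mean. ∎

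### 4.2 Short times

**Proposition 4.6.** *If $t$ is short, then $\|M_t-1\|_4\preceq\lambda(s)^{-4/9}$.*

*Proof.* By Corollary 4.4, we may assume that $\ell=\lambda(s)$ is large. Put $\vartheta=\ell^{-1}\log^2\ell$.

We begin with the variance. Let $\tau\le t$ and $\rho=s+\tau+\delta^2$. On the support of $V$ we have $\beta w\preceq1$ and $\lambda(|y|+\delta+\sqrt\tau)\succeq\lambda(\rho)$. Also, the integral of $g_{C(s+\tau)}$ against $\eta_\delta*\eta_\delta$ is $\preceq1/\rho$. Therefore

$$I(\tau):=\int_{\mathbb R^2}\frac{V(y)\,w(y)}{\lambda(|y|+\delta+\sqrt\tau)}\,g_{C(s+\tau)}(y)\,dy\preceq\frac1{\rho\lambda(\rho)}\le\frac1{(s+\tau)\lambda(s+\tau)}.$$

Since $t$ is short, $\int_0^tI(\tau)\,d\tau\preceq\vartheta$. Lemma 4.2 with $N=2$ now gives $\mathbb E\langle M\rangle_t\preceq\vartheta$. The same calculation applies to any datum whose scale is at least $s$, run for a time at most $t$.

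Next put $f=P_t1-1\ge0$, for $N=2$. As $P_t1$ increases with $t$, for $r\le t$ we have

$$\mathbb E\big[\langle M\rangle_t-\langle M\rangle_r\ \big|\ \text{noise up to time }r\big]\le\iint f(y_3,y_4)\,u(r,y_3)u(r,y_4)\,dy_3\,dy_4 .$$

Consequently

$$\mathbb E\langle M\rangle_t^2\le2\int_\sigma^t\!\!\int V(y_{12})\,f(y_3,y_4)\ \mathbb E\prod_{i=1}^4u(r,y_i)\,dy\,dr.$$

Insert Lemma 4.2, with $\tau=r-\sigma$. In the quotient $h/h_{\sqrt\tau}$, keep the factor belonging to the pair $\{1,2\}$ and bound the other five by $\omega_{\sqrt\tau}$. Fix $y_1,y_2$ and integrate first in $(y_3,y_4)$ against the Gaussian $g_{C(s+\tau)}$. The following norms refer to this measure.

- Each of the five factors has bounded moments, by Lemma 2.6(c).
- The norm $\|f\|_1$ is the variance of the mass of a datum of scale $s+\tau$, so $\|f\|_1\preceq\vartheta$.
- By (3.7) and Lemma 2.6(c), $\|f\|_9\preceq1$.

Interpolation gives $\|f\|_{9/8}\preceq\vartheta^{7/8}$. By Hölder's inequality,

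$$\mathbb E\langle M\rangle_t^2\preceq\vartheta^{7/8}\int_0^tI(\tau)\,d\tau\preceq\vartheta^{15/8}\preceq\ell^{-16/9}.$$

The Burkholder–Davis–Gundy inequality finishes the proof. ∎

### 4.3 Loss of memory

The next estimate says that the growth factor $M_T/M_t$ hardly depends on the datum, once $t$ is much larger than its scale.

**Proposition 4.7.** *Let $M$ be the mass of a datum of scale $s$. Suppose that $s\le s'$ and $2s'\le t<T$, and let $M'$ be the mass of the datum $(s',g_{s'})$. Then*

$$\mathbb E\big(M_TM'_t-M_tM'_T\big)^2\preceq\lambda(s)^8\,(s'/t)^{\alpha/2}.$$

*Proof.* Put $\psi(y)=\int\mathcal Z_{t,T}(y,y')\,dy'$. By the Chapman–Kolmogorov equation, $M_TM'_t-M_tM'_T$ equals

$$\int u(s',x_1)\,g_{s'}(x_2)\ \mathcal Z_{s',t}(x_1,y_1)\mathcal Z_{s',t}(x_2,y_2)\ \big(\psi(y_1)-\psi(y_2)\big)\,dx\,dy .$$

The three groups of factors use the noise before $s'$, between $s'$ and $t$, and after $t$. They are therefore independent. By (2.2) with $N=4$, the second moment is

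$$\int\mathbb E\big[u(s',x_1)u(s',x_3)\big]\,g_{s'}(x_2)g_{s'}(x_4)\,P_{t-s'}F(x)\,dx,$$

where

$$F(y)=\mathbb E\big[(\psi(y_1)-\psi(y_2))(\psi(y_3)-\psi(y_4))\big].$$

The function $F$ is odd under the exchange of $y_1$ and $y_2$. By (3.7), $\mathbb E\psi(y)\psi(y')\preceq w(y-y')$, so $|F|\preceq h$. Proposition 3.8 and Lemma 4.2 now bound the second moment by a constant times

$$\lambda(s)\int w(x_{13})\,h(x)\,\big(|x_{12}|/\sqrt t\big)^\alpha g_{Cs'}(x)\,dx .$$

There are seven factors $w$ in this integral, and each is $\preceq\lambda(s')\,\omega_{\sqrt{s'}}$. Lemma 2.6(c) gives the result. ∎

## 5. The expansion across scales

Fix $s_0\le\min(T/2,e^{-2})$, and define

$$\ell_k=\lambda(s_k),\qquad s_{k+1}=s_k\exp(-\log^2\ell_k).$$

Then $\ell_{k+1}=\ell_k+\log^2\ell_k\ge\ell_k+1$. In particular, $\ell_{k+1}/\ell_k\to1$ and $\sum_{i>k}\ell_i^{-4/3}\preceq\ell_k^{-1/3}$.

Let $Z(s,t)$ be the mass at time $t$ of the datum $(s,g_s)$. It depends only on the noise in $[s,t]$. For $s<s'<t$,

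$$\mathbb E\big[Z(s,t)\ \big|\ \text{noise after time }s'\big]=Z(s',t).\tag{5.1}$$

From now on, $z$ lies in a fixed compact subset of $\mathbb C$. We write

$$\zeta=\tfrac12z(z-1),\qquad Z_k=Z(s_k,T),\qquad m_k=\mathbb EZ_k^z .$$

Let $k\ge2$, and let $M$ be the mass of a datum of scale $s\in[s_k,s_{k-1}]$. Define

$$Q=\frac{M_{s_{k-2}}}{Z(s_{k-1},s_{k-2})},\qquad D=Q^z-1.$$

When the datum is $(s_k,g_{s_k})$, we denote these by $Q_k$ and $D_k$. They then depend only on the noise in $[s_k,s_{k-2}]$.

**Lemma 5.2.** *For all fixed $p,K<\infty$,*

$$\|Q^{\pm1}\|_p\preceq1,\qquad\|Q-1\|_{7/2}+\|D\|_3\preceq\ell_k^{-4/9},\qquad\|M_T^z-Q^zZ_{k-1}^z\|_3\preceq\ell_k^{-K}.$$

*Proof.* The time $s_{k-2}$ is short for both the numerator and the denominator of $Q$. We also use the inequality

$$|a^z-b^z|\le|z|\,|a-b|\,(a^{\operatorname{Re}z-1}+b^{\operatorname{Re}z-1})\qquad(a,b>0).$$

The first two bounds then follow from Corollary 4.4, Proposition 4.6 and Hölder's inequality.

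For the third, apply Proposition 4.7 with $s'=s_{k-1}$ and $t=s_{k-2}$. Here $s'/t=\exp(-\log^2\ell_{k-2})$. So the $L^2$ norm of

$$Z(s_{k-1},s_{k-2})\,(M_T-QZ_{k-1})$$

decays faster than any power of $\ell_k$. By Corollary 4.4, the positive and negative moments of all the masses involved grow at most like powers of $\ell_k$. Interpolation and Hölder's inequality show that every $L^p$ norm of $M_T-QZ_{k-1}$ also decays faster than any power. The inequality for $|a^z-b^z|$ now gives the claim. ∎

**Proposition 5.3.** *Put $v_k=\mathbb E(Q_k-1)^2$, so that $v_k\preceq\ell_k^{-8/9}$. For each $K$ there is $J$ such that, for $k\ge J+2$ and with $\bar m_k=\max_{1\le j\le J}|m_{k-j}|$,*

$$\mathbb EM_T^z=m_{k-1}+O\big(\ell_k^{-4/9}\bar m_k+\ell_k^{-K}\big),\tag{5.4}$$

$$m_k=m_{k-1}+\zeta v_k\,m_{k-2}+O\big(\ell_k^{-4/3}\bar m_k+\ell_k^{-K}\big).\tag{5.5}$$

*Proof.* Put $\Pi_0=1$ and $\Pi_j=D\,D_{k-1}\cdots D_{k-j+1}$, a product of $j$ factors. The factors in odd positions are mutually independent, and so are those in even positions. Lemma 5.2 and Hölder's inequality therefore give

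$$\|\Pi_j\|_{3/2}\preceq\ell_k^{-4j/9}\qquad(j\le J).$$

Put $Y_0=M_T$, and $Y_j=Z_{k-j}$ for $j\ge1$. By the last bound in Lemma 5.2,

$$\mathbb E[\Pi_jY_j^z]=\mathbb E[\Pi_jY_{j+1}^z]+\mathbb E[\Pi_{j+1}Y_{j+1}^z]+O(\ell_k^{-K}).$$

Now $\Pi_j$ depends only on the noise before $s_{k-j-1}$, while $Y_{j+1}$ depends only on the noise after that time. So the first term on the right is $\mathbb E[\Pi_j]\,m_{k-j-1}$. Summing over $j<J$ gives

$$\mathbb EM_T^z=\sum_{j=0}^{J-1}\mathbb E[\Pi_j]\,m_{k-j-1}+\mathbb E[\Pi_JY_J^z]+O(\ell_k^{-K}).$$

By Corollary 4.4, $\|Y_J^z\|_3\preceq\ell_k^C$ with an exponent independent of $J$. The middle term is thus $O(\ell_k^{-K})$ if $J$ is large. This proves (5.4).

For (5.5), take $D=D_k$. The coefficients $\mathbb E\Pi_j$ with $j\ge3$ are $O(\ell_k^{-4/3})$, so only $j=1$ and $j=2$ need attention. By (5.1), the conditional mean of $Q_k-1$ given the noise after $s_{k-1}$ is zero. Taylor's formula and Lemma 5.2 give

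$$\mathbb ED_k=\zeta v_k+O(\ell_k^{-4/3}),\qquad\|D_k-z(Q_k-1)\|_{3/2}\preceq\ell_k^{-8/9}.$$

Since $D_{k-1}$ depends only on the noise after $s_{k-1}$, we have $\mathbb E[(Q_k-1)D_{k-1}]=0$. Hence

$$\mathbb E\Pi_2=\mathbb E\big[(D_k-z(Q_k-1))D_{k-1}\big]=O(\ell_k^{-4/3}).\qquad∎$$

## 6. Moment theorems

We first solve the recursion (5.5), uniformly in $\delta$, and then pass to the limit.

**Theorem 6.1.** *There are entire functions $\Psi_\delta$, locally bounded uniformly in $\delta$, such that for every datum of scale $s$,*

$$\mathbb EM_T^z=(\mathbb EM_T^2)^{\zeta}\Big(\Psi_\delta(z)+O\big(\lambda(s)^{-1/3}\big)\Big),\tag{6.2}$$

*locally uniformly in $z$.*

*Proof.* Put $B_k=\mathbb EZ_k^2$. This sequence is increasing by (5.1), and $1\le B_k\preceq\ell_k$ by Lemma 4.2. Taking $z=2$ in (5.5) gives first $B_k/B_{k-1}=1+O(\ell_k^{-8/9})$, and then

$$B_k/B_{k-1}=1+v_k+O(\ell_k^{-4/3}).$$

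Set $a_k=m_kB_k^{-\zeta}$, and choose $K$ so large that $\ell_k^{-K}|B_k^{-\zeta}|\preceq\ell_k^{-4/3}$. Dividing (5.5) by $B_k^\zeta$ gives

$$a_k-a_{k-1}=-\zeta v_k(a_{k-1}-a_{k-2})+O(\ell_k^{-4/3}A_{k-1}),\qquad A_k=1+\max_{i\le k}|a_i| .$$

Fix $k_0\ge J+2$, independent of $\delta$, such that $|\zeta v_k|\le\frac14$ and $(\ell_k/\ell_{k-1})^{4/3}\le2$ for $k\ge k_0$. By Corollary 4.4, $A_{k_0}\preceq1$. Induction on $k$ now gives

$$|a_k-a_{k-1}|\le C\ell_k^{-4/3}A_{k-1}\qquad(k\ge k_0).$$

Hence $A_k\le(1+C\ell_k^{-4/3})A_{k-1}$, and $A_k$ is bounded. It follows that the entire functions $a_k$ converge locally uniformly to a limit $\Psi_\delta$, with $|a_k-\Psi_\delta|\preceq\ell_k^{-1/3}$.

For a datum of scale $s\in[s_k,s_{k-1}]$ with $k\ge k_0$, (5.4) now gives

$$\mathbb EM_T^z=B_{k-1}^\zeta\big(\Psi_\delta(z)+O(\ell_k^{-1/3})\big).$$

Since $\Psi_\delta(2)=1$, the case $z=2$ shows that $\mathbb EM_T^2=B_{k-1}(1+O(\ell_k^{-1/3}))$. This proves (6.2) for small $s$. For the remaining values of $s$ it follows from Corollary 4.4. ∎

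*Proof of Theorem 1.3.* Use the datum $(0,\varphi_\varepsilon)$. For fixed $\varepsilon$, its mass $M_T$ converges in law to $Z_\varepsilon$ as $\delta\to0$. Its moments of each real order are bounded uniformly in $\delta$, by Corollary 4.4. So $Z_\varepsilon$ is positive and has finite moments of all real orders, and $\mathbb EM_T^z\to\mathbb EZ_\varepsilon^z$.

By (6.2), any two limit points of $\Psi_\delta(z)$ as $\delta\to0$ differ by $O(\lambda(\varepsilon)^{-1/3})$, for every $\varepsilon$. Therefore $\Psi_\delta$ converges to a function $\Psi_0$. By Montel's theorem, the convergence is locally uniform and $\Psi_0$ is entire. In the same way, Lemma 4.5 shows that $c_\delta\to c_0>0$ and that

$$\mathbb EZ_\varepsilon^2=c_0\log(1/\varepsilon)+O(1).$$

Letting $\delta\to0$ in (6.2) gives (1.4), with $\Psi=c_0^\zeta\Psi_0$. Neither $c_0$ nor $\Psi_0$ depends on $\varphi$.

Next fix $\delta$ and let $\varepsilon\to0$. Then $M_T$ converges in $L^2$ to $\int\mathcal Z_{0,T}(0,y)\,dy$, which has the law of $u_\delta(T,0)$ by time reversal. All real moments stay bounded, by Lemma 4.3 and the boundedness of $V$. Thus (6.2) and Lemma 4.5 give

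$$\mathbb Eu_\delta(T,0)^z=\big(c_\delta\log(1/\delta)+O(1)\big)^\zeta\,\Psi_\delta(z),$$

and (1.5) follows.

Finally, $\Psi\ge0$ on $\mathbb R$, and $\Psi(0)=1$. Suppose that $\Psi(a)=0$ for some real $a$. For real $y$ we have $|\mathbb EZ_\varepsilon^{a+iy}|\le\mathbb EZ_\varepsilon^a$, so (1.4) gives

$$|\Psi(a+iy)+o(1)|\preceq(\log\tfrac1\varepsilon)^{y^2/2-1/3}.$$

Then $\Psi(a+iy)=0$ whenever $y^2<2/3$. This forces $\Psi\equiv0$, a contradiction. ∎

## 7. Applications and relationship to previous work

In this section $\ell=\log(1/\varepsilon)$ and $L=\log\ell$.

### 7.1 The work of Liu and Zygouras

The upper bound in (1.2) is proved in [LZ] by estimating collision diagrams, and the lower bound by the Gaussian correlation inequality. Theorem 1.3 shows that there are no sublogarithmic corrections, and that $\ell^{-z(z-1)/2}\,\mathbb EZ_\varepsilon^z$ has a positive limit. For $z\in[0,1]$ it proves their conjecture, again with a limiting constant in place of an $o(1)$ in the exponent.

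Upper bounds on fractional moments of the flow appear in [CSZ25, BCT]. Positivity of the mass was proved in [CT, Na], and [Na] also bounds its lower tail. The growth of the moments as the order tends to infinity is a different problem, studied in [GN, LW].

### 7.2 The work of Gu and Tsai

Setting $z=iy/\sqrt L$ in (1.4) shows that $(\log Z_\varepsilon+L/2)/\sqrt L$ converges to a standard Gaussian. This recovers the central limit theorem of [GT]. The full statement gives more.

**Corollary 7.1.** *As $\varepsilon\to0$,*

$$\mathbb E\log Z_\varepsilon=-\tfrac12L+(\log\Psi)'(0)+o(1),\qquad\operatorname{Var}\log Z_\varepsilon=L+(\log\Psi)''(0)+o(1),$$

*and all higher cumulants converge. For each $a>0$,*

$$\mathbb P\big(Z_\varepsilon>\ell^{\,a-1/2}\big)\sim\frac{\Psi(a)\,\ell^{-a^2/2}}{a\sqrt{2\pi L}},\qquad\mathbb P\big(Z_\varepsilon<\ell^{-a-1/2}\big)\sim\frac{\Psi(-a)\,\ell^{-a^2/2}}{a\sqrt{2\pi L}}.$$

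*The same holds for $u_\delta(T,0)$, with $\ell=\log(1/\delta)$.*

*Proof.* This is the standard passage from mod-Gaussian convergence to precise deviations [FMN]. With $Y=\log Z_\varepsilon+L/2$, we have

$$\mathbb Ee^{zY}=e^{Lz^2/2}(\Psi(z)+o(1)).$$

Taking logarithms near $z=0$ and differentiating gives the cumulants.

Now let $a\ne0$ be real, and tilt the law by $e^{aY}$. The characteristic function of $Y-aL$ becomes $e^{-Ly^2/2}\big(\Psi(a+iy)/\Psi(a)+o(1)\big)$, locally uniformly in $y$. Let $\nu$ be $\sqrt{2\pi L}$ times the tilted law of $Y-aL$.

By Fourier inversion, $\int f\,d\nu\to\int f\,dy$ for integrable $f$ with compactly supported Fourier transform, and the integrals of the translates of $f$ are uniformly bounded. So $\nu$ converges vaguely to Lebesgue measure [Br, §10.2], and gives uniformly bounded mass to unit intervals. We may therefore take $f(y)=e^{-ay}1_{\{ay>0\}}$. Undoing the tilt gives both tails. ∎

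### 7.3 The density at a typical point

Let $f_n(x)=4^n\mathscr Z_T(I_n(x))$, where $I_n(x)$ is the dyadic square of side $2^{-n}$ containing $x$.

**Corollary 7.2.** *Almost surely, $f_n(x)=n^{1/2+o(1)}$ for $\mathscr Z_T$-almost every $x$.*

*Proof.* By translation invariance, it suffices to consider $x\in[0,1)^2$. Let $\mathbb Q$ be the probability measure $\mathbb P(d\omega)\,\mathscr Z_T(dx)$ on pairs $(\omega,x)$. Under $\mathbb Q$, the sequence $1/f_n$ is a martingale, and

$$\mathbb E_{\mathbb Q}f_n^a=\mathbb Ef_n^{1+a}\preceq n^{a(a+1)/2}\qquad(a\in\mathbb R).$$

For $0<a<1$, $f_n^a$ is a submartingale and $f_n^{-a}$ is a supermartingale. The maximal inequalities give

$$\mathbb Q\Big(\max_{n\le m}f_n>m^{1/2+a}\Big)+\mathbb Q\Big(\inf_{n\ge m}f_n<m^{1/2-a}\Big)\preceq m^{-a^2/2}.$$

Apply the Borel–Cantelli lemma along $m=2^i$, and let $a\to0$. ∎

### 7.4 Related methods

The weight $h$ is a Jastrow product, a familiar ansatz in many-body physics. Y.-T. Chen [ChY] uses a ground state transform of the planar Bose gas based on a sum of pair functions. Weighted heat kernel bounds for Keller–Segel particle systems are studied in [BK, BKM]. The treatment of $W$ in §3.2 is the classical one for Kato potentials [AS].

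Splitting the mass into factors on successive time scales is also the basis of [CD, GT]. What allows us to reach constant order, and complex $z$, is that the error in Lemma 5.2 is smaller than every power of the logarithm. Lemma 4.3 is an instance of the convexity principle in [PV]; see also [ChW].

| Symbol | Meaning |
|---|---|
| $\lambda(r)$ | $1+\log_+(1/r)$ |
| $w$, $h$ | two-body profile and its product over pairs |
| $h_r$, $\Omega_r$ | size of $h$ at scale $r$, and the bound for $h/h_r$ |
| $P_t$, $p_t$ | heat kernels of $H$ and of $\mathcal L$ |
| $M_t$, $Z(s,t)$ | mass of a general datum, and of $(s,g_s)$ |
| $s_k$, $\ell_k$ | time scales of §5, and $\lambda(s_k)$ |
| $\zeta$ | $z(z-1)/2$ |

*Table 1. Notation.*

## References

[AS] M. Aizenman, B. Simon, *Brownian motion and Harnack inequality for Schrödinger operators*, Comm. Pure Appl. Math. 35 (1982).

[BCT] Q. Berger, F. Caravenna, N. Turchi, *Strong disorder for stochastic heat flow and 2D directed polymers*, preprint (2025).

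[BC] L. Bertini, N. Cancrini, *The two-dimensional stochastic heat equation: renormalizing a multiplicative noise*, J. Phys. A 31 (1998).

[BK] S. E. Boutiah, D. Kinzebulatov, *Upper bound on heat kernels of finite particle systems of Keller–Segel type*, arXiv:2508.10892.

[BKM] S. E. Boutiah, D. Kinzebulatov, K. R. Madou, *Uniform many-particle spectral gap inequality and heat kernel bounds for strong attractive interactions*, arXiv:2609.17333.

[Br] L. Breiman, *Probability*, Addison-Wesley, 1968.

[CSZ19] F. Caravenna, R. Sun, N. Zygouras, *On the moments of the (2+1)-dimensional directed polymer and stochastic heat equation in the critical window*, Comm. Math. Phys. 372 (2019).

[CSZ23] F. Caravenna, R. Sun, N. Zygouras, *The critical 2d stochastic heat flow*, Invent. Math. 233 (2023).

[CSZ25] F. Caravenna, R. Sun, N. Zygouras, *Singularity and regularity of the critical 2D stochastic heat flow*, preprint (2025).

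[ChW] W.-K. Chen, *A Gaussian convexity for logarithmic moment generating functions*, preprint (2023).

[ChY] Y.-T. Chen, *Stochastic motions of the two-dimensional many-body delta-Bose gas, II: Many-δ motions*, arXiv:2505.01704.

[CT] J. Clark, L.-C. Tsai, *Conditional GMC within the stochastic heat flow*, preprint (2025).

[CD] C. Cosco, A. Donadini, *On the central limit theorem for the log-partition function of 2D directed polymers*, preprint (2024).

[DM] A. Degeratu, R. Mazzeo, *Fredholm theory for elliptic operators on quasi-asymptotically conical spaces*, Proc. London Math. Soc. 116 (2018).

[Eh] A. Ehrhard, *Symétrisation dans l'espace de Gauss*, Math. Scand. 53 (1983).

[FKS] E. Fabes, C. Kenig, R. Serapioni, *The local regularity of solutions of degenerate elliptic equations*, Comm. Partial Differential Equations 7 (1982).

[FMN] V. Féray, P.-L. Méliot, A. Nikeghbali, *Mod-φ convergence: normality zones and precise deviations*, Springer, 2016.

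[GN] S. Ganguly, K. Nam, *Sharp moment and upper tail asymptotics for the critical 2d stochastic heat flow*, preprint (2025).

[Gr] A. Grigor'yan, *The heat equation on noncompact Riemannian manifolds*, Mat. Sb. 182 (1991).

[GQT] Y. Gu, J. Quastel, L.-C. Tsai, *Moments of the 2D SHE at criticality*, Probab. Math. Phys. 2 (2021).

[GT] Y. Gu, L.-C. Tsai, *Log log fluctuations of the stochastic heat flow*, preprint (2025).

[LW] X.-M. Li, T.-C. Wang, *Near-optimal bounds for the critical 2d SHF and the delta-Bose gas*, arXiv:2611.03191.

[LZ] Z. Liu, N. Zygouras, *On the moments of the mass of shrinking balls under the critical 2d stochastic heat flow*, arXiv:2410.14601.

[Na] M. Nakashima, *An upper bound of the lower tail of the mass of balls under the critical 2d stochastic heat flow*, preprint (2025).

[PV] G. Paouris, P. Valettas, *A Gaussian small deviation inequality for convex functions*, Ann. Probab. 46 (2018).

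[SC] L. Saloff-Coste, *Aspects of Sobolev-type inequalities*, Cambridge University Press, 2002, Chapter 5.

[Ts] L.-C. Tsai, *Stochastic heat flow by moments*, arXiv:2410.14657.
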